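# Modifying Planar and Disk Graphs to Be Bipartite: From Constant Factors to an Approximation Scheme

Claude

*Autonomous unpublished manuscript*

**Abstract.** In BIPARTIZATION, also known as ODD CYCLE TRANSVERSAL, the goal is to delete as few vertices as possible so that the remaining graph is bipartite. Deleting a disk is the extreme case of scaling it down, and for many target classes the deletion problem has approximation schemes on disk graphs. For bipartite graphs, only constant factors were known, even when the input is planar.

We show that unweighted BIPARTIZATION has a deterministic efficient polynomial-time approximation scheme (EPTAS) on intersection graphs of pseudo-disks with a given representation. In particular, a $(1+\varepsilon)$-approximate solution can be computed (1) for planar graphs in $2^{2^{O(1/\varepsilon)}}\cdot n^{O(1)}$ time, and (2) for disk graphs with arbitrary radii in $2^{2^{O(1/\varepsilon^4)}}\cdot n^{O(1)}$ time.

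## 1 Introduction

A graph modification problem asks how many operations are needed to move a graph into a fixed class $\Pi$. For geometric intersection graphs, it is natural to let the operations act on the objects. Fomin et al. [10] introduced *disk scaling* as such an operation. Depian and Sommer [8] let each scaled disk choose its radius from an interval and studied the targets of cluster, complete, and connected graphs.

Vertex deletion is the most drastic operation of this kind: a sensor is switched off instead of having its range reduced. It also underlies scaling. If $\Pi$ is hereditary, then the scaled disks of any solution form a deletion set.

For many classes $\Pi$, including edgeless graphs and forests, the deletion problem has an EPTAS on disk graphs, that is, a $(1+\varepsilon)$-approximation in $f(\varepsilon)\cdot n^{O(1)}$ time [16]. These schemes exploit that the obstructions are local, or that deleting a solution leaves a graph of small treewidth. Neither holds for bipartite graphs. Odd cycles can be long, and a bipartite disk graph can contain a huge grid.

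> **BIPARTIZATION**
> **Input:** A graph $G$.
> **Task:** Find a smallest set $X\subseteq V(G)$ such that $G-X$ is bipartite.

The problem is NP-hard on planar graphs [7], in contrast to its edge-deletion variant [12]. Goemans and Williamson [11] gave constant-factor approximations for planar graphs, even with vertex weights, and stated a ratio of $9/4$. Berman and Yaroslavtsev [5] revised that analysis and obtained the ratio $2.4$. For disk and pseudo-disk graphs, which include all planar graphs, Lokshtanov et al. [17] obtained a ratio slightly below $3$. To the best of our knowledge, no approximation scheme was known for unweighted planar graphs or for unit disk graphs.

**Our Contributions.** We give an EPTAS for BIPARTIZATION on pseudo-disk graphs (Theorem 5.3), and hence on planar graphs and disk graphs (Corollary 5.4). As the problem is NP-hard and its optimum is at most $n$, a fully polynomial scheme would imply P = NP. The result also applies to disk scaling when shrunken disks retain at most one neighbor (Corollary 6.1).

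The algorithm repeatedly improves a known solution $S$. The colorings left by $S$ and by an optimal solution differ on a region of the plane, whose boundary we call a *wall*. Close to $S$, the wall can branch heavily and pass through many overlapping disks. We show that beyond a suitable constant distance from $S$, it behaves like a small number of paths, and its cost is essentially their length. We reroute these paths through a planar spanner (Section 4).

Afterwards, all disks far from $S$ and from the spanner may be left unmodified. Deleting $\varepsilon|S|$ further disks leaves a problem of bounded treewidth (Section 5). A preprocessing step ensures that every disk is small in the metric used by these arguments (Section 3).

Several ingredients come from earlier work.

- Viewing bipartization in the plane as a parity problem for curves goes back to Hadlock [12] for edges, and was used by Fiorini et al. [9] for vertices.
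- Building a spanner and then reducing its treewidth is the framework of Klein [15]. We use his subset spanner [14] and the clustering theorem of Bateni, Hajiaghayi, and Marx [4] as black boxes. Kisfaludi-Bak and Marx [13] recently gave approximation schemes for Subset TSP and Steiner Tree on geometric intersection graphs.
- Section 3 follows the reduction to bounded *local radius* of Lokshtanov et al. [16]. We include a proof for pseudo-disks.
- Lemma 5.1 combines Baker's layering [2] with the idea behind planar region decompositions [1].

## 2 Preliminaries

A *solution* for $G$ is a set $X$ such that $G-X$ is bipartite, and $\mathrm{opt}(G)$ is the minimum size of a solution. Colorings take values in $\{0,1\}$. We write $\oplus$ both for addition modulo 2 and for the symmetric difference of edge sets. An edge set is *even* if every node has even degree in it, where loops count twice.

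**Pseudo-Disk Graphs.** A family of *pseudo-disks* consists of closed regions bounded by simple closed curves. Any two boundaries are disjoint or cross transversally in exactly two points, and no three boundaries share a point. We call the members *disks* and identify them with the vertices of their intersection graph $G$. The *ply* is the maximum number of disks with a common point. The input includes the arrangement of the boundaries.

Ordinary disks have this form after a tiny generic enlargement, which does not change $G$. Every planar graph also has such a representation. Take a plane drawing and thicken each vertex together with its half-edges, so that the two halves of an edge overlap in a small lens.

**The Cell Graph.** Let $\mathcal A$ be the plane graph formed by the boundaries. Its vertices, called *corners*, are the crossing points and one additional point on each boundary. While $\mathcal A$ is disconnected, we join two of its components by an auxiliary arc, which does not split any face.

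The faces of $\mathcal A$ are the *cells*, and the *cell graph* $M$ is the plane dual of $\mathcal A$. Auxiliary arcs become loops of $M$, and every other edge of $M$ crosses the boundary of exactly one disk. The cells of a disk induce a connected subgraph of $M$, and two disks intersect if and only if they share a cell. A cell is *empty* if it lies in no disk, and *private* if it lies in exactly one. Distances between cells are measured in $M$.

**Observation 2.1.** *If the ply is at most $p$, then at most $\ell/2+2p$ disks contain a cell of a given path of length $\ell$ in $M$.*

Indeed, a disk that contains a cell of the path but neither end is both entered and left.

**Observation 2.2.** *Let $K$ be an open connected set, and let $u_1,\dots,u_k$ be pairwise disjoint disks such that each $\partial u_i\cap K$ is connected or empty. Then $K\setminus\bigcup_i u_i$ is connected or empty.*

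To see this, take a curve in $K$ with both ends outside the disks. Between its first and last contact with $u_i$, reroute it just outside of $\partial u_i\cap K$.

**Flips and Walls.** A *flip* is a map $\beta$ from the corners to $\{0,1\}$. Its *wall* is the set of edges of $M$ that are dual to arcs whose ends have different values. By planar duality, the walls are exactly the even edge sets of $M$. An edge set *cuts* a disk if one of its edges is incident with a cell of the disk.

**Observation 2.3.** *If the wall of $\beta$ does not cut a disk $v$, then $\beta$ takes the same value $\beta(v)$ on all corners in $v$. Two intersecting disks that are not cut have the same value.*

This holds since the boundary of each cell is connected in $\mathcal A$ and the cells of $v$ are connected in $M$. In particular, if $\chi$ properly colors a set of disks none of which is cut, then so does $\chi\oplus\beta$.

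**Tools.** We use four published results.

**Proposition 2.4** (Sharir [19]). *There is a constant $c$ such that $k$ pseudo-disks of ply at most $p$ have at most $cpk$ intersecting pairs.*

The cited bound is $O(pk)$ on the number of crossing points. There are also at most $pk$ nested pairs.

**Proposition 2.5** (Prize-collecting clustering [4]; see also [3]). *Given a graph with unit edge costs and a potential $\phi(x)\ge0$ for each node, one can find in polynomial time a subgraph $Z$ with at most $2\sum_x\phi(x)$ edges and the following property. For every subgraph $L$, there is a node set $Q$ with $\sum_{x\in Q}\phi(x)\le|E(L)|$ such that any two nodes outside $Q$ that are connected in $L$ are connected in $Z$.*

**Proposition 2.6** (Subset spanner [14]). *Let $\delta\in(0,1]$, and let $R$ be a set of nodes of a planar graph that is contained in a connected subgraph with $s$ edges. One can find, in time polynomial in the graph size and $1/\delta$, a subgraph with $O(s/\delta^4)$ edges that preserves all distances between nodes of $R$ up to a factor $1+\delta$.*

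**Proposition 2.7** ([18, 2]). *A subgraph of a planar graph that is contained in $h$ consecutive levels of a breadth-first search has treewidth $O(h)$. A corresponding tree decomposition can be found in polynomial time.*

## 3 A Reduction to Tame Instances

We call a family of pseudo-disks *$(p,\rho)$-tame* if its graph is connected, its ply is at most $p$, and any two cells of the same disk are at distance at most $\rho$. The representation of a connected planar graph from Section 2 is $(2,2)$-tame. Thus, this section is not needed for planar graphs.

Fix $\delta\in(0,1]$, and set $p:=\lceil2/\delta\rceil+1$ and $m:=\lceil cp(1+1/\delta)\rceil$. We apply the following rules in order.

**Rule 1.** While some point lies in more than $p$ disks, delete all these disks and add them to the solution.

**Rule 2.** Simultaneously delete all disks whose neighborhood contains a matching with $m$ edges, and add them to the solution.

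**Rule 3.** While more than $|N|$ disks have the same open neighborhood $N$, remove one of them from the instance.

Let $A$ be the set of disks added to the solution, and let $G'$ be the remaining graph.

**Lemma 3.1.** *We have $|A|+\mathrm{opt}(G')\le(1+2\delta)\,\mathrm{opt}(G)$. Any solution for $G'$ can be turned in polynomial time into a solution for $G-A$ that is no larger.*

*Proof.* Let $X$ be an optimal solution for $G$. The cliques deleted by Rule 1 are disjoint. Each has at least $p-1$ disks in $X$ and at most two outside of $X$. Hence, Rule 1 deletes at most $\delta|X|$ disks outside of $X$.

Suppose that Rule 2 deletes $a$ disks outside of $X$. Each of them forms a triangle with each of its $m$ matching edges, so it has at least $m$ neighbors in $X$ after Rule 1. Proposition 2.4 gives $ma\le cp(a+|X|)$, and thus $a\le\delta|X|$. Since $X\setminus A$ is a solution for $G-A$, the inequality follows.

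For the second statement, undo one application of Rule 3, which removed a disk $u$. If another disk with neighborhood $N$ is not in the solution, then $u$ can take its color. Otherwise, the solution contains at least $|N|$ such disks. We replace them by $N$, which isolates them and $u$. ∎

**Lemma 3.2.** *Every connected component of $G'$ is $(p,\rho)$-tame for some $\rho=2^{O(m^2)}$.*

*Proof.* The ply is at most $p$ by Rule 1. By Rule 2, the neighborhood of each disk $w$ has a vertex cover $C(w)$ of size at most $2m$. Fix a disk $v$, and let
$$\mathcal C_1:=\{v\}\cup C(v),\qquad \mathcal C_2:=\mathcal C_1\cup\bigcup_{w\in\mathcal C_1}C(w).$$
The disks in $I:=N(v)\setminus C(v)$ are pairwise disjoint. Call $u\in I$ *irregular* if

1. $u$ is contained in the union of $\mathcal C_1$, or
2. $u$ contains a disk of $\mathcal C_1$ or a crossing point of two boundaries from $\mathcal C_1$.

The other disks of $I$ are *regular*.

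**There are few irregular disks.** By disjointness, there are $O(m^2)$ disks of the second kind. Let $u\notin\mathcal C_2$ be of the first kind, and let $w$ be a neighbor of $u$. A point of $u\cap w$ lies in some $a\in\mathcal C_1$. Either $w=a$, or $uw$ is an edge within $N(a)$ and hence $w\in C(a)$. Thus, $N(u)\subseteq\mathcal C_2$. By Rule 3, there are at most $|\mathcal C_2|\,2^{|\mathcal C_2|}$ such disks $u$.

Let $\mathcal C$ consist of $\mathcal C_1$ and the irregular disks. Then $|\mathcal C|=2^{O(m^2)}$, and every disk that meets $v$ is regular or belongs to $\mathcal C$.

**Regular disks can be avoided.** Let $u$ be regular. It is disjoint from the irregular disks. Each $a\in\mathcal C_1$ that meets $u$ does so in one side of a single arc of $\partial a$ running across $u$. These arcs are pairwise disjoint, and some point of $u$ lies in none of these sides. Therefore, the sets $u\cap a$ with $a\in\mathcal C$ are pairwise nested or disjoint.

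Now let $K$ be a connected component of the interior of an intersection of disks from $\mathcal C$. By the above, $\partial u\cap K$ is connected or empty for each regular $u$. By Observation 2.2, the set $K^\circ$ obtained from $K$ by removing all regular disks is connected or empty.

**Bounding the distances.** Let $z$ be a cell of $v$ that lies in no regular disk. Take $K$ to be the component containing $z$ of the interior of the intersection of all disks that contain $z$. If $K^\circ=z$, we call $z$ *final*. Distinct final cells lie in distinct faces of the arrangement of $\mathcal C$, so there are $O(|\mathcal C|^2)$ of them.

If $z$ is not final, then it has a neighboring cell in $K^\circ$. This cell lies in all disks containing $z$, in one more disk, and in no regular disk. Hence, we reach a final cell within $p$ steps.

Finally, every cell of $v$ inside a regular disk $u$ has an arc on $\partial u$, since the arcs running across $u\cap v$ are disjoint. It is therefore adjacent to a cell of $v$ that lies in no regular disk.

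Altogether, the cells of $v$ induce a connected graph in which every node is within distance $p+1$ of one of $O(|\mathcal C|^2)$ final cells. Its diameter is $O(p\,|\mathcal C|^2)$. ∎

## 4 A Sparse Skeleton for Near-Optimal Solutions

In this section, $G$ is $(p,\rho)$-tame, $S\neq\emptyset$ is an arbitrary solution, and $\delta\in(0,1]$. Set
$$\lambda_0:=\max\{p,\,3\rho+2\},\qquad \lambda:=\lceil\lambda_0e^{2/\delta}\rceil .$$
We compute a set $Y$ of cells whose size is linear in $|S|$, and show that some near-optimal solution stays within distance $\lambda$ of $Y$. Section 4.1 describes the construction. Sections 4.2 and 4.3 are used only in the analysis.

### 4.1 Constructing the Skeleton

Choose one cell in each disk of $S$, and call these cells *terminals*. The *depth* of a cell is its distance to the nearest terminal. A *cluster* is a connected component of the subgraph of $M$ induced by the cells of depth at most $\lambda$.

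For each cluster $K$, we compute a tree $T_K$ inside $K$ that contains its terminals and has at most $2\lambda+1$ edges per terminal. To obtain it, assign each cell of $K$ to a nearest terminal. Whenever two adjacent cells are assigned to different terminals, these terminals are joined in $K$ by a path of length at most $2\lambda+1$. Choosing such paths along a spanning tree of the terminals gives the bound.

Contract each $T_K$ into a single node of potential $|E(T_K)|/\delta$, give potential zero to all other nodes, and apply Proposition 2.5. The resulting subgraph $Z$ and the trees $T_K$ together have $O(\lambda|S|/\delta)$ edges. The terminals in one connected component of their union form a *group*.

For each group, compute a spanner in $M$ by Proposition 2.6. The *skeleton* $Y$ consists of the terminals and all cells of these spanners. Thus,
$$|Y|=O(\lambda\delta^{-5}|S|).\tag{1}$$

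### 4.2 The Wall of an Optimal Solution

Let $X$ be an optimal solution. Let $\chi_0$ and $\chi$ be proper colorings of $G-S$ and $G-X$, respectively. For $i\in\{0,1\}$, let $V_i$ be the set of disks outside of $S\cup X$ on which $\chi\oplus\chi_0$ equals $i$. No disk of $V_0$ meets a disk of $V_1$.

Let $\beta$ be the flip that has value 1 exactly on the corners lying in a disk of $V_1$, and let $W$ be its wall. All corners in a disk of $V_i$ have value $i$. Therefore:

**(W1)** $W$ cuts only disks of $S\cup X$, and $\chi(v)=\chi_0(v)\oplus\beta(v)$ for all $v\notin S\cup X$.

Call a cell *deep* if its depth exceeds $2\rho$, and call a disk *plain* if it contains a deep cell. By tameness, a plain disk is neither in $S$ nor adjacent to $S$. Hence, it lies in no triangle, and its neighbors are pairwise disjoint. By Observation 2.2, it has at most one private cell.

**(W2)** Every non-loop edge of $W$ between deep cells joins an empty cell to the private cell of a disk of $X$.

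To see this, let the edge be dual to an arc of $\partial u$. Then $u$ is plain and is cut by $W$, so $u\in X$. Suppose that the arc lies in another disk $v$. Then both of its ends lie in $u$ and in $v$. They lie in no third disk, as $u$ is in no triangle. So they have the same value under $\beta$, a contradiction.

**(W3)** We may assume that $W$ contains no cycle or loop all of whose cells are deep.

Such a cycle cuts only disks of $X$. Let $\gamma$ be a flip whose wall is this cycle, and replace $\beta$ by $\beta\oplus\gamma$ and $\chi$ by $\chi\oplus\gamma$. By Observation 2.3, $\chi$ remains proper. The wall only loses edges, so (W1) and (W2) remain true. Repeating this step gives (W3).

For $j>2\rho$, we define:

- $t_j$, the number of edges of $W$ between depth $j$ and depth $j+1$;
- $F_j$, the set of edges of $W$ with an endpoint of depth greater than $j$;
- $X_j$, the set of disks of $X$ that have a private cell of depth greater than $j$.

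The next lemma says that, at a suitable depth, the wall has few entry points and its length is paid for by $X_j$.

**Lemma 4.1.** *There is a $j\in[\lambda_0,\lambda]$ with $j\,t_j\le\delta|X|$ and $|F_j|\le2|X_j|+3t_j$.*

*Proof.* Let $j>2\rho$. By (W2) and (W3), $F_j$ is a forest, and each of its edges joins an empty cell to a private cell.

Consider the edges of $F_j$ whose empty cell has depth greater than $j$. Suppose that there are $x$ of them, incident with $e$ empty cells and $q$ private cells. Since $W$ is even, each of these empty cells is incident with at least two of the edges. Thus, $2e\le x\le e+q$, which gives $x\le2q$.

We have $q\le|X_j|+t_j$, and $F_j$ has at most $t_j$ further edges. Hence, $|F_j|\le2|X_j|+3t_j$ for every such $j$.

We also have $q\le|X|$. Using this for $j=\lambda_0-1$ gives $\sum_{i\ge\lambda_0}t_i\le2|X|$. Since $\sum_{i=\lambda_0}^{\lambda}1/i>2/\delta$, some $j\in[\lambda_0,\lambda]$ satisfies $j\,t_j\le\delta|X|$. ∎

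### 4.3 Rerouting the Wall

**Lemma 4.2.** *There is a solution $X'$ with $|X'|\le(1+19\delta)\,\mathrm{opt}(G)$ such that every disk of $X'$ contains a cell within distance $\lambda$ of $Y$.*

*Proof.* Take $j$ from Lemma 4.1, and write $F:=F_j$ and $t:=t_j$. We replace $F$ by three kinds of paths.

**Step 1: Connecting to the terminals.** For each of the $t$ edges of $W$ between depths $j$ and $j+1$, take a shortest path from its endpoint of depth $j$ to a terminal. Let $L$ be the union of $F$ and these paths, and let $E_1$ be their symmetric difference. Both have at most
$$\ell:=|F|+jt\le2|X_j|+4\delta|X|$$
edges. The nodes of odd degree in $E_1$ are terminals, and there are at most $t$ of them.

Each cluster $K$ contains an even number of these odd nodes. Indeed, the paths that end in $K$ correspond to the edges of $W$ leaving the set of cells of $K$ with depth at most $j$. The number of these edges is even because $W$ is even.

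**Step 2: Passing through cheap clusters.** Apply the guarantee of Proposition 2.5 to the image of $L$ in the contracted graph. We obtain a set $Q$ of clusters with $\sum_{K\in Q}|E(T_K)|\le\delta\ell$. Any two clusters outside of $Q$ that are connected by the image of $L$ have their terminals in the same group.

For each $K\in Q$, pair up the odd nodes of $E_1$ in $K$ by edge-disjoint paths in $T_K$. This is possible for any even set of nodes in a tree. Let $E_2$ be the symmetric difference of $E_1$ and all these paths. Then $|E_2|\le(1+\delta)\ell$, and the odd nodes of $E_2$ are terminals in clusters outside of $Q$.

**Step 3: Using the spanners.** Decompose $E_2$ into edge-disjoint cycles and paths, where the paths pair up the odd nodes. After contracting the trees, each of these paths is a walk in the image of $L$. Its two ends therefore lie in the same group. For each path, take a shortest path between its ends in the spanner of that group. These spanner paths have total length at most $(1+\delta)^2\ell$.

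**The new solution.** Let $\mathcal P$ consist of the shortest paths from Step 1, the tree paths from Step 2, and the spanner paths from Step 3. It has at most $2t$ paths, of total length at most
$$jt+\delta\ell+(1+\delta)^2\ell\le\delta|X|+(1+4\delta)\ell .$$
Let $D$ be the set of disks that contain a cell of a path in $\mathcal P$, and define
$$X':=(X\setminus X_j)\cup D .$$
By Observation 2.1 and $pt\le jt\le\delta|X|$, we have
$$|D|\le\tfrac{\delta}{2}|X|+(1+4\delta)\bigl(|X_j|+2\delta|X|\bigr)+4\delta|X|\le|X_j|+19\delta|X| .$$
This proves the size bound.

**The graph $G-X'$ is bipartite.** By construction, the symmetric difference of $F$ and all paths of $\mathcal P$ is even. Let $\gamma$ be a flip with this wall. It cuts only disks of $X\cup D$. Put $\beta':=\beta\oplus\gamma$. The wall $W'$ of $\beta'$ consists of edges of $W\setminus F$ and edges of paths in $\mathcal P$.

We claim that $W'$ cuts no disk $v\in X_j\setminus D$. All cells of $v$ have depth at least $j+1-\rho\ge2\rho+3$. By (W2) and (W3), any edge of $W$ at a cell of $v$ is therefore incident with the private cell of $v$, and so it belongs to $F$. As $v\notin D$, the claim follows.

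We can thus define
$$\chi'(v):=\begin{cases}\chi(v)\oplus\gamma(v)&\text{if } v\notin X\cup D,\\ \chi_0(v)\oplus\beta'(v)&\text{if } v\in X_j\setminus D.\end{cases}$$
By (W1), disks outside of $X\cup D\cup S$ are not cut by $W'$ and satisfy the second formula as well.

Consider an edge $uv$ of $G-X'$. If neither endpoint is in $X_j$, then it is properly colored by Observation 2.3. Otherwise, one endpoint is plain, so neither is in $S$. Then both satisfy the second formula and neither is cut by $W'$. Hence, $\beta'(u)=\beta'(v)$, and the edge is properly colored because $\chi_0(u)\ne\chi_0(v)$.

**The solution is close to $Y$.** Every cell of a path in $\mathcal P$ has depth at most $\lambda$ or belongs to $Y$. This handles the disks of $D$.

Suppose that all cells of some $v\in X\setminus X_j$ have depth greater than $j$. Then $v$ is plain and has no private cell. It is covered by its pairwise disjoint neighbors and, being connected, lies inside one of them. So $v$ has degree one, which contradicts the optimality of $X$. ∎

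## 5 An Approximation Scheme for BIPARTIZATION

Lemma 4.2 allows us to treat each region far from $Y$ as a single node with two states. Such a node stands for many disks and cannot be deleted cheaply. We therefore need to reduce treewidth while protecting these nodes. Furthermore, the number of deletions must depend on $|Y|$ and not on the size of the graph.

### 5.1 Reducing the Treewidth

**Lemma 5.1.** *Let $H$ be a connected planar graph, let $I$ be an independent set of $H$, and let $\emptyset\ne Y\subseteq V(H)\setminus I$. Suppose that every node of $H-I$ is within distance $r\ge1$ of $Y$ in $H-I$. For every integer $k\ge1$, one can find in polynomial time a set $U\subseteq V(H)\setminus I$ with $|U|\le4(r+1)|Y|/k$ and a tree decomposition of $H-U$ of width $O(rk)$.*

*Proof.* Embed $H$ in the plane. For each node of $I$, join its rotationally consecutive neighbors by new edges. After removing $I$, we obtain a connected plane multigraph $B$ in which each node of $I$ lies in its own face. Let $B^+$ be obtained from $B$ by placing a node in every face and joining it to all nodes on that face. Then $H$ is a subgraph of $B^+$.

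Fix a shortest-path forest of $B$ rooted at $Y$. Its root paths have length at most $r$. Assign levels to the nodes of $B^+$ by a breadth-first search from one node of $Y$. Let $h:=6r+12$. For $i\ge0$, let $y_i$ be the number of nodes of $Y$ with level strictly between $ih$ and $(i+1)h$.

**Claim.** *One can find a set $U_i\subseteq V(B)$ with $|U_i|\le4(r+1)y_i$ that meets every path of $B^+$ from a node of level at most $ih$ to a node of level at least $(i+1)h$.*

Call these nodes *low* and *high*, respectively. We may assume that a high node exists. Let $\tau:=ih+3r+6$. Consider the edges of $B$ that separate a face whose node has level at most $\tau$ from a face whose node has a larger level. Their endpoints have level $\tau$ or $\tau+1$, and their drawing separates all low nodes from all high nodes.

Let $J$ consist of these edges and the root paths of their endpoints. All nodes of $J$ have levels in $[\tau-r,\tau+r+1]$. In particular, the forest part of $J$ has at most $y_i$ trees. The low nodes are connected in $B^+$, so they lie in one face of $J$, the *low face*.

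Call a face of $J$ *high* if it contains a high node. From a high node, follow the search tree down to level $\tau+2r+4$, and then walk at most $r+1$ steps to a node of $Y$. This walk avoids $J$ and ends at a node counted by $y_i$. Hence, there are at most $y_i$ high faces.

Now delete non-forest edges from $J$ as long as the low face does not merge with a high face. Each remaining non-forest edge has the low face on one side and a high face on the other. Since every face is bounded by some non-forest edge, at most $y_i+1$ faces remain. By Euler's formula and the bound on the number of trees, at most $2y_i$ non-forest edges remain.

Let $U_i$ be the set of nodes on the root paths of their endpoints. Then $|U_i|\le4(r+1)y_i$, and $U_i$ contains the nodes of every remaining cycle. Any low node and any high node are separated by such a cycle. This proves the claim.

Choose a residue class modulo $k$ whose values $y_i$ sum to at most $|Y|/k$, and let $U$ be the union of the corresponding sets $U_i$. Each component of $B^+-U$ lies within $(k+1)h$ consecutive levels. The lemma follows from Proposition 2.7. ∎

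### 5.2 Improving a Given Solution

**Lemma 5.2.** *Given a $(p,\rho)$-tame instance $G$, a solution $S$, and $\delta\in(0,1]$, one can compute a solution of size at most*
$$(1+19\delta)\,\mathrm{opt}(G)+\delta|S|$$
*in $2^{(p\rho)^{O(1)}2^{O(1/\delta)}}\cdot n^{O(1)}$ time.*

*Proof.* We may assume that $S\ne\emptyset$. Compute $Y$ as in Section 4.1, and let $r:=\lambda+\rho+1$. Call a cell *remote* if its distance from $Y$ exceeds $r$. A *remote region* is a connected component of the subgraph of $M$ induced by the remote cells. Let $H$ be obtained from $M$ by contracting each remote region, and let $I$ be the set of contracted nodes.

Apply Lemma 5.1 with
$$k:=\left\lceil\frac{4p(r+1)|Y|}{\delta|S|}\right\rceil .$$
Let $D$ be the set of disks that contain a cell of $U$. Then $|D|\le p|U|\le\delta|S|$. By (1), the resulting tree decomposition of $H-U$ has width $(p\rho)^{O(1)}2^{O(1/\delta)}$.

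**A labeling problem on $H-U$.** Fix a proper coloring $\chi_0$ of $G-S$. Each node of $H-U$ labels some disks of $G-D$ with $0$, $1$, or *deleted*, as follows.

- A non-remote cell labels the disks of $G-D$ that contain it. It may use each of the colors $0$ and $1$ at most once.
- A remote region chooses a bit $b$. It gives the label $\chi_0(v)\oplus b$ to every disk $v$ of $G-D$ that contains one of its cells. These disks are not in $S$, because $Y$ contains the terminals.

Adjacent nodes must agree on every disk that both of them label. The nodes that label a fixed disk of $G-D$ form a connected subgraph of $H-U$, so every such disk receives a single label. The cost is the number of disks labeled *deleted*, where each disk is charged to one fixed node that labels it.

Every node has at most $3^p$ possible states, and all constraints are on edges. Hence, dynamic programming over the tree decomposition finds a cheapest labeling within the stated time.

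We return $D$ together with the disks labeled *deleted*. This is a solution, because two remaining disks that intersect share a cell and therefore have different colors.

**The cost of the labeling.** Let $X'$ be the solution from Lemma 4.2, and let $\chi'$ be a proper coloring of $G-X'$. It suffices to show that $X'$ and $\chi'$ define a valid labeling. That is, for each remote region $\Phi$, the disks containing a cell of $\Phi$ must avoid $X'$, and $\chi'\oplus\chi_0$ must be constant on them.

By tameness, every disk containing a cell at distance more than $\lambda+\rho$ from $Y$ lies outside of $S\cup X'$. This applies to the cells of $\Phi$ and to their neighbors. We now use three facts.

- Disks containing the same cell are adjacent.
- Two adjacent nonempty cells lie in a common disk.
- Since $G$ is connected, the boundary of an empty cell is connected. So the disks along this boundary induce a connected subgraph of $G$, and each of them contains a cell adjacent to the empty cell.

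Following paths in $\Phi$, we see that all disks containing a cell of $\Phi$ lie in one component of $G-(S\cup X')$. On such a component, the two proper colorings $\chi'$ and $\chi_0$ differ by a constant. Thus, the cheapest labeling costs at most $|X'|$. ∎

### 5.3 Combining All Steps

**Theorem 5.3.** *Given a family of $n$ pseudo-disks with intersection graph $G$ and $\varepsilon\in(0,1]$, one can deterministically compute a solution of size at most $(1+\varepsilon)\,\mathrm{opt}(G)$ in $2^{2^{O(1/\varepsilon^4)}}\cdot n^{O(1)}$ time.*

*Proof.* Set $\delta:=\varepsilon/25$ and apply Rules 1–3. By Lemma 3.2, each component $G_0$ of the remaining graph $G'$ is $(p,\rho)$-tame with $p=O(1/\delta)$ and $\rho=2^{O(1/\delta^4)}$. Bipartite components need no deletions, so assume that $\mathrm{opt}(G_0)\ge1$.

Start with the trivial solution $V(G_0)$, and apply Lemma 5.2 to the current solution $i:=\lceil\log_2n\rceil+1$ times. The final solution has size at most
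$$\frac{1+19\delta}{1-\delta}\,\mathrm{opt}(G_0)+\delta^in\le(1+22\delta)\,\mathrm{opt}(G_0)+\delta\le(1+23\delta)\,\mathrm{opt}(G_0).$$
By Lemma 3.1, we obtain a solution for $G$ of size at most
$$|A|+(1+23\delta)\,\mathrm{opt}(G')\le(1+25\delta)\,\mathrm{opt}(G).$$
The running time follows from Lemma 5.2. ∎

For planar graphs, we skip Section 3 and use $p=\rho=2$ on each component.

**Corollary 5.4.** BIPARTIZATION *has an EPTAS on disk graphs with given disks. On planar graphs, it has an EPTAS with running time $2^{2^{O(1/\varepsilon)}}\cdot n^{O(1)}$.*

## 6 Generalizations and Concluding Remarks

We showed that bipartite graphs are not an obstacle to approximation schemes for vertex deletion in planar and disk graphs. Several related questions remain open.

**Scaling to Bipartite Graphs.** In the model of Depian and Sommer [8], we are given unit disks and may scale some of them to radii in $[r_{\min},r_{\max}]$. Our result covers the instances in which shrinking is as effective as deleting.

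**Corollary 6.1.** *Suppose that $r_{\min}<1$ and that every center has at most one other center within distance $1+r_{\min}$. Then minimizing the number of scaled disks needed to obtain a bipartite graph has an EPTAS.*

*Proof.* The scaled disks of any feasible radius assignment form a solution to BIPARTIZATION, since the other disks induce an unchanged graph. Conversely, if we shrink the disks of a solution to $r_{\min}$, then each of them has degree at most one and lies on no cycle. So the two optima agree, and Theorem 5.3 applies. ∎

Our proof does not cover general scaling instances. There, a shrunken disk can serve two walls while still separating them, so the cost of a deep wall is no longer its length.

**Weighted Variants.** Lemma 4.1 uses that all disks have the same cost. With weights, one expensive vertex far from $S$ can be shared by many parts of the wall. It remains open whether weighted BIPARTIZATION has an approximation scheme on planar graphs.

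**Other Open Questions.** For disk graphs, our algorithm needs the disks, whereas the schemes in [16] need only the graph. It would be interesting to remove this requirement, and to reduce the dependence on $1/\varepsilon$ to a single exponential.
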